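\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\vhi}{\varphi}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ent}{Ent}

\title{A rearrangement inequality for repulsive Coulomb gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By the Rogers--Brascamp--Lieb--Luttinger inequality, the partition function of
$N$ mutually attracting particles is largest, among containers of given volume,
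in a ball. We solve the corresponding problem for particles that repel each
other through the Coulomb potential, or any radial superharmonic potential. In
every dimension $d\ge2$, for every $N$ and at every temperature, symmetric
decreasing rearrangement of the one-body weights lowers the partition function.
We determine the cases of equality. By duality we deduce that the
multi-marginal Coulomb transport cost, with or without entropy, increases when
the marginals are rearranged.\medskip

\noindent\textbf{Keywords and phrases.} Coulomb gas, rearrangement,
multi-marginal optimal transport.\medskip

\noindent\textbf{2020 Mathematics Subject Classification.} 26D15, 31B15, 49Q22,
82B05.
\end{abstract}

\maketitle

\section{Introduction}

This article concerns the effect of the shape of a container on a gas of
finitely many repelling charges. We show that, at given volume, the ball is the
only container in which the free energy is maximal.

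Fix $d\ge2$ and $N\ge2$. The Coulomb kernel is $G(x):=g(|x|)$, where
\[
g(r):=r^{2-d}\quad\text{if }d\ge3,\qquad\qquad g(r):=-\log r\quad\text{if }d=2.
\]
We write $J$ for the range of $g$, so that $J=(0,\infty)$ or $J=\R$. The energy
of a configuration $x=(x_1,\dots,x_N)\in(\R^d)^N$ is
\[
W(x):=\sum_{i<j}w_{ij}(x_i-x_j).
\]
Given measurable weights $f_1,\dots,f_N\ge0$ on $\R^d$, the partition function is
\[
Z(f_1,\dots,f_N):=\int e^{-W(x)}\prod_{i=1}^Nf_i(x_i)\,dx.
\]
The inverse temperature is included in the $w_{ij}$. The choice $f_i=\chi_A$
describes a container $A$, and $f_i=e^{-v}$ an external potential $v$.

Let $f^*$ be the symmetric decreasing rearrangement of $f$. If the $w_{ij}$ are
radial and attractive, that is non-decreasing in $|x|$, then replacing each $f_i$
by $f_i^*$ increases $Z$~\cite{Rogers,BLL}. The problem we address is whether
repulsion reverses this inequality. For $N=2$ it does, by Riesz's inequality.
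For $N\ge3$ it does not in general (see Remark~\ref{rem_counter}), so the answer
depends on the law of repulsion.

\subsection{Main results}\hfill

We work under the following hypothesis.
\begin{enumerate}
\item[(H)] For all $i<j$, $w_{ij}=\psi_{ij}\circ G$ with $\psi_{ij}:J\to\R$
concave and non-decreasing, and $w_{ij}(0):=\sup\psi_{ij}$.
\end{enumerate}
Equivalently, the $w_{ij}$ are radial and superharmonic on $\R^d$. Examples are
the non-negative multiples of $G$, of $|x|^{-s}$ with $0<s\le d-2$, of $-\log|x|$
and of $-|x|^p$ with $p>0$.

\begin{theorem}\label{thm_Z}
Assume (H). For all measurable $f_1,\dots,f_N\ge0$,
\begin{equation}\label{ineqZ}
Z(f_1,\dots,f_N)\ge Z(f_1^*,\dots,f_N^*).
\end{equation}
Suppose in addition that the $w_{ij}$ are strictly decreasing in $|x|$, that
$|\{f_i>t\}|<\infty$ for all $i$ and $t>0$, and that
$0<Z(f_1,\dots,f_N)<\infty$. Then equality holds if and only if there is
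$a\in\R^d$ such that $f_i=f_i^*(\cdot-a)$ almost everywhere for every $i$.
\end{theorem}

Inequality~\eqref{ineqZ} is a special case of a comparison between the joint
laws of the $M:=N(N-1)/2$ Coulomb pair energies.

\begin{theorem}\label{thm_convex}
Let $F:J^M\to[0,\infty)$ be convex, and non-increasing in each variable. Set
\begin{equation}\label{defK}
K(x):=F\big((G(x_i-x_j))_{i<j}\big).
\end{equation}
Then for all measurable $f_1,\dots,f_N\ge0$,
\[
\int K(x)\prod_if_i(x_i)\,dx\ge\int K(x)\prod_if_i^*(x_i)\,dx.
\]
\end{theorem}

Our last theorem prescribes the distributions of the particles instead of the
weights. Given probability densities $\rho=(\rho_1,\dots,\rho_N)$, let
$\Pi(\rho)$ be the set of probability measures on $(\R^d)^N$ with these
marginals. For $T\ge0$ we set
\[
\C_T(\rho):=\inf\Big\{\int W\,d\pi
+T\Ent(\pi\,|\,\rho_1\otimes\dots\otimes\rho_N):\pi\in\Pi(\rho)\Big\},
\]
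where $\Ent$ is the relative entropy. The last term is absent when $T=0$.

\begin{theorem}\label{thm_OT}
Assume (H), and assume that $W$ is bounded from below or that the $\rho_i$ have
compact supports. Then for every $T\ge0$,
\[
\C_T(\rho_1,\dots,\rho_N)\le\C_T(\rho_1^*,\dots,\rho_N^*).
\]
\end{theorem}

\begin{corollary}\label{coro_ball}
Let $R_1,\dots,R_N>0$. Among densities as in Theorem~\ref{thm_OT} with
$\rho_i\le1/|B_{R_i}|$, the cost $\C_0$ is maximised by the uniform densities on
the concentric balls $B_{R_i}$.
\end{corollary}

Here is an outline of the proofs. The main step towards Theorem~\ref{thm_convex}
concerns measures carried by surfaces. Let $h_i$ be the potential of finitely
many positive point charges. We distribute the $i$-th particle on a level set of
$h_i$ according to the flux of $\nabla h_i$. As the level sets recede to infinity
they become round, and we prove that the rescaled average of $K$ decreases along
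the way (Proposition~\ref{prop_convex}). To this end we move all the particles
at once, with velocities $E\nabla h_i/|\nabla h_i|^2$, where $E$ is the identity
or an elementary antisymmetric matrix. These motions preserve the flux measures,
and the sum of the squares of their generators annihilates every $G(x_i-x_j)$.

By approximation, spheres are then optimal among measures whose potentials obey
a given upper bound (Proposition~\ref{prop_pot}). To pass from potentials to
volumes, we cut an arbitrary set into thin layers whose potentials are bounded
like those of spherical shells (Lemma~\ref{lem_peel}).

For Theorem~\ref{thm_OT} we write $\C_T$ as a supremum over dual potentials and
rearrange these. This scheme is used by Candau-Tilh, Goldman and
Merlet~\cite{CGM} for a two-marginal transport problem, where the rearranged
potentials are controlled by the Brunn--Minkowski inequality. Here they are
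controlled by Theorem~\ref{thm_convex}.

\subsection{Motivation}\hfill

The Coulomb gas lies between two classical isoperimetric statements. For $N=2$
there is Riesz's inequality. For $N\to\infty$ at zero temperature there is the
theorem of Poincar\'e, Faber, P\'olya and Szeg\H{o} that balls minimise capacity
at given volume. For finite $N\ge3$ we are aware of the following results.
\begin{enumerate}[--]
\item If the functions $-w_{ij}$ are convex, \eqref{ineqZ} follows from Christ's
form~\cite{Christ} of the inequality of~\cite{Rogers,BLL}. This covers $-|x|^p$
for $p\ge1$, but no singular potential.
\item For $d=2$, zero temperature and a single container, the optimality of the
disc for the logarithmic energy is the inequality between area and $N$-diameter,
see~\cite{BMMPR}.
\end{enumerate}
To our knowledge the general case was open, and in particular that of three
Coulomb charges in $\R^3$ at positive temperature. We do not know of a printed
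statement of it as a conjecture.

In the plane, conformal maps are a standard tool for such comparisons. Two-point
energies of equilibrium measures are treated in this way by
Laugesen~\cite{Laugesen}. Our vector fields replace the conformal map in higher
dimension. Monotone quantities along the level sets of a single electrostatic
potential are studied by Agostiniani and Mazzieri~\cite{AM}. A related problem of
Erd\H{o}s, in which one point moves and the others are fixed, is the subject of
the recent preprint~\cite{Goel}.

A second motivation comes from density functional theory. For $d=3$, $w_{ij}=G$
and equal marginals, $\C_0$ is the functional of strictly correlated
electrons~\cite{Seidl,BDG,CFK}. Up to one-body entropies, which are invariant
under rearrangement, $\C_T$ is the free energy functional of classical
particles~\cite{CCL}. Theorem~\ref{thm_OT} identifies the largest value of these
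functionals among densities with a given distribution function.

We leave two questions open: the Riesz potentials $|x|^{-s}$ with $d-2<s<d$, and
the cases of equality in Theorem~\ref{thm_OT}.

\subsection{Organization of the article}\hfill

Section~\ref{sec_prelim} collects the classical facts that we use.
Section~\ref{sec_level} contains the monotonicity along level sets.
Theorems~\ref{thm_convex} and~\ref{thm_Z} are proved in Section~\ref{sec_Z}, and
Theorem~\ref{thm_OT} and its corollary in Section~\ref{sec_OT}.

\section{Notation and preliminary results}\label{sec_prelim}

\subsection{Notation}\hfill

We write $B_r$ for the open ball of radius $r$ centred at $0$, $\sigma_r$ for the
uniform probability measure on $\partial B_r$, and $t_+:=\max(t,0)$. Narrow
convergence means convergence against bounded continuous functions.

For a measurable set $A$, $A^*$ is the open centred ball of volume $|A|$. We
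agree that $A^*=\emptyset$ if $|A|=0$ and $A^*=\R^d$ if $|A|=\infty$. For
measurable $f\ge0$ we set $f^*:=\int_0^\infty\chi_{\{f>t\}^*}\,dt$, so that
$\{f^*>t\}=\{f>t\}^*$ for $t\ge0$.

Under (H), each $w_{ij}$ is locally integrable, non-increasing in $|x|$, and
continuous with values in $(-\infty,+\infty]$. If $\gamma:\R\to[0,\infty)$ is
convex and non-increasing, then $\gamma\circ W$ has the form~\eqref{defK}. This
applies to $e^{-W}$ and to $(s-W)_+$ for $s\in\R$.

\subsection{Rearrangements}\hfill

The layer cake formula and the inequality $|A\cap C|\le|A^*\cap C^*|$ give, for
$f,k\ge0$,
\begin{equation}\label{HL}
\int fk\le\int f^*k^*,
\end{equation}
and, if $f$ and $k$ are integrable,
\begin{equation}\label{contr}
\int(f^*-k^*)_+\le\int(f-k)_+.
\end{equation}
We also need Riesz's inequality and Lieb's description of its equality cases.

\begin{theorem}[Theorems 3.7 and 3.9 of~\cite{LL}]\label{thm_Riesz}
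Let $A,C\subset\R^d$ have finite positive measure and let $k\ge0$ be bounded and
non-increasing on $[0,\infty)$. Then
\[
\int_A\int_Ck(|x-y|)\,dy\,dx\le\int_{A^*}\int_{C^*}k(|x-y|)\,dy\,dx.
\]
If $k$ is strictly decreasing and equality holds, then $A$ and $C$ are concentric
balls up to null sets.
\end{theorem}

\subsection{Potential theory}\hfill

Let $c_d>0$ be such that $-\Delta G=c_d\delta_0$. The potential of a compactly
supported finite measure $\nu$ is $U^\nu:=G*\nu$. The next statement combines
Frostman's theorem with the isocapacitary inequality. See~\cite[Theorems 3.3.4
and 5.3.5]{Ransford} for $d=2$, and~\cite[Chapter II]{Landkof}
and~\cite[Theorem 11.17]{LL} for $d\ge3$.

\begin{theorem}\label{thm_cap}
Let $r>0$. Every compact set of volume at least $|B_r|$ carries a probability
measure $\mu$ such that $U^\mu\le g(r)$ on $\R^d$.
\end{theorem}

\begin{definition}
For a compactly supported probability measure $\nu$ and $r>0$, we set
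\[
\nu^{(r)}:=-\frac1{c_d}\Delta\min\big(U^\nu,g(r)\big).
\]
\end{definition}

We have $\delta_0^{(r)}=\sigma_r$, and $\nu^{(r)}=\nu$ if $U^\nu\le g(r)$.
Dilating $\nu$ and multiplying $r$ by the same factor dilates $\nu^{(r)}$ by this
factor.

\begin{lemma}\label{lem_sweep}
The distribution $\nu^{(r)}$ is a probability measure, supported within distance
$r$ of $\supp\nu$. If the probability measures $\nu_k$ are supported in a fixed
ball, $U^{\nu_k}\to U^\nu$ in $L^1_{\rm loc}$ and $r_k\to r>0$, then
$\nu_k^{(r_k)}\to\nu^{(r)}$ narrowly.
\end{lemma}

\begin{proof}
The function $\min(U^\nu,g(r))$ is superharmonic, so $\nu^{(r)}\ge0$. It agrees
with $U^\nu$ at distance larger than $r$ from $\supp\nu$. This locates the support
and shows that $\nu^{(r)}-\nu$, the Laplacian of a compactly supported function,
has mass zero. In the second assertion the truncated potentials converge in
$L^1_{\rm loc}$. The measures thus converge as distributions, and narrowly since
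their supports are uniformly bounded.
\end{proof}

\section{Study of the interaction on level sets of potentials}\label{sec_level}

We call a function $F$ as in Theorem~\ref{thm_convex} \emph{regular} if it is
smooth and there is $s_*\in J$ such that $F$ is unchanged when a coordinate larger
than $s_*$ is replaced by $s_*$. The function $K$ of~\eqref{defK} then extends
smoothly to $(\R^d)^N$. Throughout this section $F$ is regular, and
\[
\overline K(r_1,\dots,r_N):=\int K\,d\sigma_{r_1}\cdots d\sigma_{r_N}.
\]
The goal is the following comparison.

\begin{proposition}\label{prop_pot}
Let $r_1,\dots,r_N>0$ and let $\nu_1,\dots,\nu_N$ be compactly supported
probability measures with $U^{\nu_i}\le g(r_i)$ on $\R^d$. Then
\[
\int K\,d\nu_1\cdots d\nu_N\ge\overline K(r_1,\dots,r_N).
\]
\end{proposition}

\subsection{Vector fields attached to one potential}\label{sub_one}\hfill

Let $\nu$ be a probability measure with finite support and let $r>0$. We set
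\[
h:=U^\nu/g(r)\quad\text{if }d\ge3,\qquad\qquad h:=U^\nu-g(r)\quad\text{if }d=2.
\]
From now on $\lambda>0$ and $\tau\in J$ are related by $\tau=g(\lambda)$. Then
$\{h=\tau\}=\{U^\nu=g(\lambda r)\}$, and we define
\[
\mu_\tau:=\nu^{(\lambda r)},\qquad\qquad D_\tau:=\{h>\tau\}.
\]
By Lemma~\ref{lem_sweep}, $\tau\mapsto\mu_\tau$ is narrowly continuous.

The function $h$ is harmonic outside $\supp\nu$. It tends to $+\infty$ at the
atoms and to $\inf J$ at infinity. Hence $D_\tau$ is bounded, and $h^{-1}(I)$ is a
compact subset of $\R^d\setminus\supp\nu$ for every compact $I\subset J$. Since $h$
is real-analytic and non-constant, its level sets are Lebesgue negligible.
Moreover, a real-analytic function has finitely many critical values on each
compact subset of its domain~\cite{Soucek}. The critical values of $h$ therefore
form a locally finite subset of $J$. At a regular value,
\begin{equation}\label{flux}
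\mu_\tau=\kappa\,|\nabla h|\,\mathcal H^{d-1}\big|_{\{h=\tau\}},
\end{equation}
where $\kappa=g(r)/c_d$ if $d\ge3$ and $\kappa=1/c_d$ if $d=2$.

Let $E_0$ be the identity matrix and let $E_\alpha$, $1\le\alpha\le d(d-1)/2$, be
the matrices $e_a\otimes e_b-e_b\otimes e_a$ with $a<b$. For $v\in\R^d$ we have
$\sum_{\alpha\ge1}E_\alpha v\otimes E_\alpha v=|v|^2E_0-v\otimes v$, that is
\begin{equation}\label{iso}
\sum_{\alpha\ge0}E_\alpha v\otimes E_\alpha v=|v|^2E_0.
\end{equation}
On the open set $O:=\{x\notin\supp\nu:\nabla h(x)\ne0\}$ we define
\[
\xi:=\frac{\nabla h}{|\nabla h|^2},\qquad\qquad V_\alpha:=(E_\alpha\xi)\cdot\nabla.
\]
Notice that $V_0h=1$ and $V_\alpha h=0$ for $\alpha\ge1$.

\begin{lemma}\label{lem_fields}\hfill
\begin{enumerate}[(i)]
\item We have $\sum_{\alpha\ge0}V_\alpha^2=|\xi|^2\Delta$ on $O$. In particular this
operator annihilates linear functions.
\item For $u\in C^\infty(O)$ and every regular value $\tau$,
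\[
\int V_0u\,d\mu_\tau=\frac{d}{d\tau}\int u\,d\mu_\tau,\qquad\qquad
\int V_\alpha u\,d\mu_\tau=0\quad\text{for }\alpha\ge1.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The fields $E_\alpha\nabla h$ are divergence free. For $\alpha=0$ this holds because
$h$ is harmonic, and for $\alpha\ge1$ because $E_\alpha$ is antisymmetric. Hence
\begin{equation}\label{divform}
|\nabla h|^2\,V_\alpha u=\dv(u\,E_\alpha\nabla h).
\end{equation}
Applying this to $V_\alpha u$ and summing, we find by~\eqref{iso}
\[
|\nabla h|^2\sum_\alpha V_\alpha^2u
=\dv\Big(|\nabla h|^2\sum_\alpha(E_\alpha\xi\otimes E_\alpha\xi)\nabla u\Big)=\Delta u.
\]
This is (i).

Let now $\zeta$ be smooth and compactly supported in an interval of regular values.
Then $\zeta(h)u$ has compact support in $O$. We apply~\eqref{divform} to this
function and integrate. By the coarea formula and~\eqref{flux},
\[
\int\zeta(\tau)\Big(\int V_\alpha u\,d\mu_\tau\Big)d\tau
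=-\delta_{\alpha0}\int\zeta'(\tau)\Big(\int u\,d\mu_\tau\Big)d\tau.
\]
The inner integrals depend smoothly on the regular value $\tau$, and (ii) follows.
\end{proof}

\subsection{The monotonicity formula}\hfill

\begin{proposition}\label{prop_convex}
Let $\nu_1,\dots,\nu_N$ be probability measures with finite supports and let
$r_1,\dots,r_N>0$. The function
\[
Q(\lambda):=\int K(x/\lambda)\,d\nu_1^{(\lambda r_1)}(x_1)\cdots
d\nu_N^{(\lambda r_N)}(x_N)
\]
is non-increasing on $(0,\infty)$ and tends to $\overline K(r_1,\dots,r_N)$ as
$\lambda\to\infty$.
\end{proposition}

\begin{proof}
We add an index $i$ to the objects of Section~\ref{sub_one} associated with
$(\nu_i,r_i)$. With $\tau=g(\lambda)$, we set
\[
\boldsymbol\mu_\tau:=\bigotimes_i\mu_{i,\tau},\qquad
\Phi(\tau,x):=\lambda^{2-d}K(x/\lambda),\qquad
m(\tau):=\int\Phi(\tau,\cdot)\,d\boldsymbol\mu_\tau=\lambda^{2-d}Q(\lambda).
\]
The function $\Phi$ is smooth on $J\times(\R^d)^N$ and $m$ is continuous on $J$. Let
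$J'\subset J$ be the set of values which are regular for all the $h_i$. Its
complement in $J$ is locally finite. We show in the first three steps that $m$ is
convex.\medskip

\noindent\textit{Step 1. A formula for $m''$.}

On $\mathcal O:=J\times O_1\times\dots\times O_N$ we consider the operators
\[
Y_0:=\partial_\tau+\sum_iV_{i,0},\qquad
Y_\alpha:=\sum_iV_{i,\alpha}\quad(\alpha\ge1),\qquad
\LL:=\sum_{\alpha\ge0}Y_\alpha^2,
\]
where $V_{i,\alpha}$ acts on the variable $x_i$. Let $\Psi\in C^\infty(\mathcal O)$ and
$\tau\in J'$. Lemma~\ref{lem_fields}~(ii), applied in each variable, gives
\[
\frac d{d\tau}\int\Psi\,d\boldsymbol\mu_\tau=\int Y_0\Psi\,d\boldsymbol\mu_\tau,
\qquad\qquad\int Y_\alpha\Psi\,d\boldsymbol\mu_\tau=0\quad(\alpha\ge1).
\]
We use the first identity twice and the second with $\Psi=Y_\alpha\Phi$. On $J'$ this
yields
\begin{equation}\label{mprime}
m'(\tau)=\int Y_0\Phi\,d\boldsymbol\mu_\tau,\qquad\qquad
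m''(\tau)=\int\LL\Phi\,d\boldsymbol\mu_\tau.
\end{equation}

\noindent\textit{Step 2. We have $\LL\Phi\ge0$ on $\mathcal O$.}

By continuity it suffices to consider points at which the $x_i$ are distinct. Fix
$i<j$ and let $v:=\xi_i(x_i)-\xi_j(x_j)$. Then $Y_\alpha(x_i-x_j)=E_\alpha v$ for all
$\alpha\ge0$, while $\LL(x_i-x_j)=0$ by Lemma~\ref{lem_fields}~(i). By the chain rule
and~\eqref{iso}, the function $G_{ij}:=G(x_i-x_j)$ satisfies
\[
\LL G_{ij}=\sum_{\alpha\ge0}D^2G(x_i-x_j)[E_\alpha v,E_\alpha v]
=|v|^2\,\Delta G(x_i-x_j)=0.
\]
Also $\LL\tau=0$. Thus $\LL$ annihilates every component of
$u:=(\tau,(G_{ij})_{i<j})$.

Now $\Phi=H\circ u$, where for $(\tau,s)\in J\times J^M$,
\[
H(\tau,s):=\tau F(s/\tau)\quad\text{if }d\ge3,\qquad
H(\tau,s):=F\big(s-(\tau,\dots,\tau)\big)\quad\text{if }d=2.
\]
In both cases $H$ is convex: it is the perspective of a convex function, or its
composition with a linear map. The chain rule gives
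\[
\LL\Phi=\sum_{\alpha\ge0}D^2H(u)[Y_\alpha u,Y_\alpha u]\ge0.
\]

\noindent\textit{Step 3. Crossing the critical values.}

By the previous steps, $m''\ge0$ on $J'$. For $\tau\in J'$, the outer normal of
$D_{i,\tau}$ is $-\nabla h_i/|\nabla h_i|$. Using~\eqref{flux} and the divergence
theorem, we rewrite the first identity of~\eqref{mprime} as
\[
m'(\tau)=\int\partial_\tau\Phi\,d\boldsymbol\mu_\tau
-\sum_i\kappa_i\int\Big(\int_{D_{i,\tau}}\Delta_{x_i}\Phi\,dx_i\Big)
\prod_{j\ne i}d\mu_{j,\tau}(x_j).
\]
The right-hand side is continuous on the whole of $J$. Indeed $\Phi$ is smooth, the
$\mu_{j,\tau}$ are narrowly continuous, the level sets of $h_i$ are negligible, and
all the supports are bounded locally uniformly in $\tau$. Since $m$ is continuous and
$J\setminus J'$ is locally finite, $m$ is of class $C^1$ with non-decreasing
derivative. So $m$ is convex on $J$.\medskip

\noindent\textit{Step 4. Conclusion.}

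Let $\nu_{i,\lambda}$ be the image of $\nu_i$ under $x\mapsto x/\lambda$. The image of
$\nu_i^{(\lambda r_i)}$ under the same map is $\nu_{i,\lambda}^{(r_i)}$. As
$\lambda\to\infty$ we have $U^{\nu_{i,\lambda}}\to G$ in $L^1_{\rm loc}$, so that
$\nu_{i,\lambda}^{(r_i)}\to\sigma_{r_i}$ by Lemma~\ref{lem_sweep}. Hence
$Q(\lambda)\to\overline K(r_1,\dots,r_N)$.

If $d\ge3$, it follows that $m(\tau)\to0$ as $\tau\to0$. By convexity, $Q=m(\tau)/\tau$
is non-decreasing in $\tau$. If $d=2$, then $Q=m(\tau)$ is convex in $\tau$ with a
finite limit at $-\infty$, and is again non-decreasing in $\tau$. Since $\tau$ is a
decreasing function of $\lambda$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_pot}]
Let $\nu_{i,k}$ be the image of $\nu_i$ under rounding to the lattice
$k^{-1}\mathbb Z^d$. Translations are continuous in $L^1_{\rm loc}$, so
$U^{\nu_{i,k}}\to U^{\nu_i}$ in $L^1_{\rm loc}$. By Lemma~\ref{lem_sweep},
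$\nu_{i,k}^{(r_i)}\to\nu_i^{(r_i)}=\nu_i$ narrowly, with uniformly bounded supports.
Proposition~\ref{prop_convex} with $\lambda=1$ gives
\[
\int K\,d\nu_{1,k}^{(r_1)}\cdots d\nu_{N,k}^{(r_N)}\ge\overline K(r_1,\dots,r_N),
\]
and we let $k\to\infty$.
\end{proof}

\section{Balls minimise the partition function}\label{sec_Z}

\subsection{Decomposition into layers}\hfill

The next lemma removes from a set an outer layer with small potential. The
construction is a form of partial balayage, see~\cite{GS}.

\begin{lemma}\label{lem_peel}
Let $0<r<R$ and let $f:\R^d\to[0,1]$ be measurable and compactly supported, with
$\int f=|B_R|$. There exists $\phi$ such that
\[
0\le\phi\le f,\qquad\int\phi=|B_R\setminus B_r|,\qquad
U^\phi\le g(r)\int\phi\quad\text{on }\R^d.
\]
\end{lemma}

\begin{proof}
The functions $\phi$ satisfying the first two conditions form a non-empty, convex
and weakly compact subset $\mathcal A$ of $L^2$. Convolution with $G$ is a compact
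operator on $L^2$ of a bounded set, so $\int\phi\,U^\phi$ has a minimiser $\phi$ in
$\mathcal A$. Its potential $U:=U^\phi$ is continuous and tends to $\inf J$ at
infinity.

By the first order condition, $\phi$ minimises
$\widetilde\phi\mapsto\int\widetilde\phi\,U$ over $\mathcal A$. The bathtub
principle~\cite[Theorem 1.14]{LL} for the measure $f\,dx$ provides $c\in\R$ such that,
almost everywhere,
\[
\phi=f\ \text{ on }\{U<c\},\qquad\qquad\phi=0\ \text{ on }\{U>c\}.
\]
Since $\phi\neq0$, we have $U\le c$ somewhere, and thus $c\in J$. The open set
$\{U>c\}$ is then bounded. The function $U$ is harmonic in it and equals $c$ on its
boundary, so this set is empty. Therefore $U\le c$ on $\R^d$.

It remains to estimate $c$. The set $C:=\{U=c\}$ is compact and
$|C|\ge\int(f-\phi)=|B_r|$. Let $\mu$ be the measure on $C$ given by
Theorem~\ref{thm_cap}. Then
\[
c=\int U\,d\mu=\int\phi\,U^\mu\le g(r)\int\phi.\qedhere
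\]
\end{proof}

\subsection{The inequality}\hfill

\begin{proof}[Proof of Theorem~\ref{thm_convex}]~\\
\textit{Step 1. Reduction to compact sets and regular $F$.}

Since $K\ge0$, the layer cake formula reduces the statement to
\begin{equation}\label{sets}
\int_{A_1\times\dots\times A_N}K\ge\int_{A_1^*\times\dots\times A_N^*}K
\end{equation}
for measurable sets $A_i$ of positive measure. By inner regularity and monotone
convergence, we may assume that the $A_i$ are compact. On both domains of
integration we then have $G(x_i-x_j)\ge s_0$ for some $s_0\in J$.

For $k\ge1$, let $\theta_k:J\to J$ be smooth, concave and non-decreasing, equal to the
identity below $k$ and constant above $k+1$. Let $\eta_k$ be a smooth probability
density supported in $(0,1/k)^M$ and set
\[
F_k(s):=\int F\big(\theta_k(s_1)+y_1,\dots,\theta_k(s_M)+y_M\big)\,\eta_k(y)\,dy.
\]
As $F$ is convex and non-increasing, so is $F_k$, and $F_k$ is regular. Moreover
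$F_k\to F$ pointwise, and $0\le F_k\le F(s_0,\dots,s_0)$ on $[s_0,\infty)^M$ for
$k\ge s_0$. By dominated convergence, it suffices to prove~\eqref{sets} for regular
$F$.\medskip

\noindent\textit{Step 2. Summing over layers.}

Write $A_i^*=B_{R_i}$, fix an integer $n\ge2$ and let $r_{i,k}:=kR_i/n$. We apply
Lemma~\ref{lem_peel} to $\chi_{A_i}$, then to the remainder, and so on. This produces
functions $\phi_{i,n-1},\dots,\phi_{i,1}\ge0$ with $\sum_k\phi_{i,k}\le\chi_{A_i}$ and
\[
m_{i,k}:=\int\phi_{i,k}=|B_{r_{i,k+1}}\setminus B_{r_{i,k}}|,\qquad\qquad
U^{\phi_{i,k}}\le m_{i,k}\,g(r_{i,k}).
\]
Proposition~\ref{prop_pot} applies to the probability densities
$\phi_{i,k}/m_{i,k}$. Since $K\ge0$,
\[
\int_{A_1\times\dots\times A_N}K\ge
\sum_{k_1,\dots,k_N=1}^{n-1}m_{1,k_1}\cdots m_{N,k_N}\,
\overline K(r_{1,k_1},\dots,r_{N,k_N}).
\]
The function $\overline K$ extends continuously to $[0,\infty)^N$. As $n\to\infty$, the
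right-hand side converges to the integral of $\overline K(|x_1|,\dots,|x_N|)$ over
$A_1^*\times\dots\times A_N^*$. By integration in polar coordinates, this is the
right-hand side of~\eqref{sets}.
\end{proof}

\subsection{The cases of equality}\hfill

\begin{proof}[Proof of Theorem~\ref{thm_Z}]
Inequality~\eqref{ineqZ} is Theorem~\ref{thm_convex} for $K=e^{-W}$. Equality holds for
common translates of the $f_i^*$ because $W$ is translation invariant. We prove the
converse under the additional hypotheses.\medskip

\noindent\textit{Step 1. Characteristic functions.}

Suppose that equality holds for $f_i=\chi_{A_i}$, with $0<|A_i|<\infty$. Let
$\mathbf A:=\prod_iA_i$ and $\mathbf B:=\prod_iA_i^*$. By Theorem~\ref{thm_convex},
\[
\int_{\mathbf A}(s-W)_+\ge\int_{\mathbf B}(s-W)_+\qquad\text{for all }s\in\R.
\]
Since $e^{-W}=\int_\R(s-W)_+e^{-s}\,ds$, this is an equality between finite numbers for
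almost every $s$. As $|\mathbf A|=|\mathbf B|$, the function $\min(W,s)$ then has the
same integral over $\mathbf A$ and $\mathbf B$. Letting $s\to\infty$ we obtain
\begin{equation}\label{sameW}
\int_{\mathbf A}W=\int_{\mathbf B}W\in\R.
\end{equation}

Let $P$ and $P'$ be uniformly distributed on $\mathbf A$ and $\mathbf B$.
Theorem~\ref{thm_Riesz} with $k=\chi_{[0,t)}$ shows that $|P_i-P_j|$ is stochastically
larger than $|P'_i-P'_j|$. Therefore
\[
-\infty\le\mathbb E\,w_{ij}(P_i-P_j)\le\mathbb E\,w_{ij}(P'_i-P'_j)<\infty.
\]
By~\eqref{sameW}, the two expectations are finite and equal for every pair. Because
$w_{ij}$ is strictly decreasing, $|P_i-P_j|$ and $|P'_i-P'_j|$ have the same law. Thus
equality holds in Theorem~\ref{thm_Riesz} for $k(t)=e^{-t}$, and the $A_i$ are
concentric balls.\medskip

\noindent\textit{Step 2. General weights.}

By the layer cake formula and the finiteness of $Z$, equality holds for the sets
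$\{f_i>t_i\}$ for almost every $(t_1,\dots,t_N)\in\prod_i(0,\|f_i\|_\infty)$. By Step~1
these sets are balls whose centres satisfy $a_1(t_1)=\dots=a_N(t_N)$. As $N\ge2$,
Fubini's theorem shows that all the functions $a_i$ agree almost everywhere with a
single point $a$. Hence $f_i=f_i^*(\cdot-a)$ almost everywhere.
\end{proof}

\begin{remark}\label{rem_counter}
Hypothesis (H) cannot be replaced by monotonicity. Take $d=N=3$ and
$w_{ij}(x)=\beta|x|^{-13}$. Let $A$ be the union of two disjoint balls of radius
$2^{-1/3}$, so that $A^*=B_1$. Of any three points of $A$, two lie in the same ball,
whence $W\ge2^{-26/3}\beta$ on $A^3$. Equilateral triangles show that the infimum of
$W$ on $B_1^3$ is at most $3^{-11/2}\beta$. Since $3^{-11/2}<2^{-26/3}$,
inequality~\eqref{ineqZ} fails for $f_i=\chi_A$ and large $\beta$.
\end{remark}

\section{Rearrangement increases the transport cost}\label{sec_OT}

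In this section the hypotheses of Theorem~\ref{thm_OT} are in force. We set
$S_i:=\supp\rho_i$, $S:=\prod_iS_i$ and $\rho^*:=(\rho_1^*,\dots,\rho_N^*)$. The energy
$W$ is bounded from below on $S$, and also on $\prod_i\supp\rho_i^*$. For
$\vhi=(\vhi_i)\in\prod_iC_b(S_i)$ we write $\oplus\vhi(x):=\sum_i\vhi_i(x_i)$ and
\[
\Lambda_0(\vhi):=\sup_S\,(\oplus\vhi-W),\qquad
\Lambda_T(\vhi):=T\log\int e^{(\oplus\vhi-W)/T}\prod_i\rho_i(x_i)\,dx\quad(T>0).
\]
The following duality is standard. We recall the argument since the cost is
singular.

\begin{lemma}\label{lem_dual}
For $T\ge0$ we have
$\C_T(\rho)=\sup_\vhi\big\{\sum_i\int\vhi_i\rho_i-\Lambda_T(\vhi)\big\}$.
\end{lemma}

\begin{proof}
For probability measures $\nu_i$ on $S_i$, let $\mathcal J(\nu)$ be the infimum of
$\int W\,d\pi+T\Ent(\pi\,|\,\bigotimes_i\rho_i)$ over the plans $\pi$ with marginals
$\nu_i$. Set $\mathcal J:=+\infty$ on all other $N$-tuples of finite signed measures.
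The functional $\mathcal J$ is convex, proper and bounded from below. It is narrowly
lower semi-continuous: plans with narrowly convergent marginals are tight, and both
terms are lower semi-continuous in $\pi$. Its Legendre transform at $\vhi$ is
\[
\sup_\pi\Big\{\int(\oplus\vhi-W)\,d\pi
-T\Ent\big(\pi\,|\,\textstyle\bigotimes_i\rho_i\big)\Big\}=\Lambda_T(\vhi),
\]
where $\pi$ ranges over the probability measures on $S$. For $T>0$ this is the Gibbs
variational formula. The Fenchel--Moreau theorem concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_OT}]
Fix $\vhi$ and $\pi\in\Pi(\rho^*)$. By Lemma~\ref{lem_dual} it is enough to prove that
\begin{equation}\label{goal}
\int W\,d\pi+T\Ent\big(\pi\,|\,{\textstyle\bigotimes_i}\rho_i^*\big)
\ge\sum_i\int\vhi_i\rho_i-\Lambda_T(\vhi).
\end{equation}
The right-hand side does not change when constants are added to the $\vhi_i$. We
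may thus assume that $\vhi_i\ge1$ on $S_i$, and we extend $\vhi_i$ by $0$ outside
$S_i$.\medskip

\noindent\textit{Step 1. The case $T=0$.}

We claim that
\begin{equation}\label{admissible}
\sum_i\vhi_i^*(x_i)-\Lambda_0(\vhi)\le W(x)\qquad
\text{for all }x\in S_1^*\times\dots\times S_N^*.
\end{equation}
For such $x$ we have $\vhi_i^*(x_i)\ge1$. Choose $0<t_i<\vhi_i^*(x_i)$ and set
$A_i:=\{\vhi_i>t_i\}\subset S_i$, so that $x_i\in A_i^*$. Let
$s:=\sum_it_i-\Lambda_0(\vhi)$. By definition of $\Lambda_0$, the function $(s-W)_+$
vanishes on $\prod_iA_i$. By Theorem~\ref{thm_convex}, its integral over the open set
$\prod_iA_i^*$ is zero. As it is continuous, $W(x)\ge s$. Letting
$t_i\uparrow\vhi_i^*(x_i)$ proves~\eqref{admissible}.

The plan $\pi$ is concentrated on $\prod_iS_i^*$. Integrating~\eqref{admissible} against
$\pi$ and using~\eqref{HL}, we obtain~\eqref{goal}.\medskip

\noindent\textit{Step 2. The case $T>0$.}

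Let $f_i:=\rho_ie^{\vhi_i/T}$. We have $\rho_i\le f_i\le C\rho_i$ for some constant $C$,
and hence $\rho_i^*\le f_i^*\le C\rho_i^*$. We may therefore write
$f_i^*=\rho_i^*e^{\widetilde\vhi_i/T}$ with $\widetilde\vhi_i$ bounded. The Gibbs
variational formula and Theorem~\ref{thm_Z}, applied to $W/T$, give
\begin{align*}
\int W\,d\pi+T\Ent\big(\pi\,|\,{\textstyle\bigotimes_i}\rho_i^*\big)
&\ge\sum_i\int\widetilde\vhi_i\rho_i^*-T\log\int e^{-W/T}\prod_if_i^*(x_i)\,dx\\
&\ge\sum_i\int\widetilde\vhi_i\rho_i^*-\Lambda_T(\vhi).
\end{align*}
It remains to check that $\int\widetilde\vhi_i\rho_i^*\ge\int\vhi_i\rho_i$. For
$0<a\le b$,
\[
a\log\frac ba=b-a-\int_0^1(tb-a)_+\,\frac{dt}t.
\]
Consequently
\[
\frac1T\int\vhi_i\rho_i
=\int(f_i-\rho_i)-\int_0^1\Big(\int(tf_i-\rho_i)_+\Big)\frac{dt}t,
\]
and the same identity holds for $\widetilde\vhi_i$, $\rho_i^*$ and $f_i^*$. The first
term on the right is invariant under rearrangement. We conclude by~\eqref{contr}.
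\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro_ball}]
Let $\vhi$ be as in the previous proof. The bound $\rho_i\le1/|B_{R_i}|$ implies that
$B_{R_i}\subset S_i^*$, and that $\int_A\rho_i\le|A^*\cap B_{R_i}|/|B_{R_i}|$ for every
measurable $A$. By the layer cake formula,
\[
\int\vhi_i\rho_i\le\frac1{|B_{R_i}|}\int_{B_{R_i}}\vhi_i^*.
\]
Let $\pi$ be any plan whose marginals are uniform on the $B_{R_i}$.
Integrating~\eqref{admissible} against $\pi$, we get
$\int W\,d\pi\ge\sum_i\int\vhi_i\rho_i-\Lambda_0(\vhi)$. By Lemma~\ref{lem_dual},
$\int W\,d\pi\ge\C_0(\rho)$, which is the claim.
\end{proof}

\end{document}
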